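\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Specialthm}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\p}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\AKh}{\mathrm{AKh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Knot homology and changes of coordinate]{Knot homology via coherent sheaves and changes of coordinate}
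\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study changes of the coordinate $z$ in the Cautis--Kamnitzer construction of Khovanov homology. Translations in characteristic $p$ show that annular Khovanov homology cannot grow when a link is lifted to a cyclic cover of $p$-power degree, so that cables dominate covers. Formal changes of coordinate act on Khovanov homology itself, and give a faithful action of the positive Witt algebra by operators of bidegree $(2r,2r)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Khovanov homology and coverings}
An \textbf{annular link} is a link $K$ in the solid torus. Its annular Khovanov homology $\AKh(K;\kk)$, over a field $\kk$, was defined by Asaeda--Przytycki--Sikora \cite{APS}. When $K$ lies in a ball, this is the usual Khovanov homology $\Kh(K;\kk)$.

The $m$-fold cyclic cover of the solid torus is again a solid torus, so the preimage $\widetilde K_m$ of $K$ is again an annular link. When $m$ is a power of a prime $p$, there is a Smith inequality
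\begin{equation}\label{eq:smith}
\dim \AKh(K;\Fp)\le \dim \AKh(\widetilde K_m;\Fp),
\end{equation}
due to Stoffregen--Zhang \cite{SZ} and Borodzik--Politarczyk--Silvero \cite{BPS}, following Zhang \cite{Zh}. This bounds the base by the cover. To extract geometric information from the base one wants a bound in the other direction, since quantities such as entropy become visible in covers.

\subsection{Changes of coordinate}
Cautis--Kamnitzer \cite{CK1} constructed Khovanov homology from coherent sheaves on varieties $Y_n$, which parametrize chains of $\kk[z]$-lattices. Rescaling $z$ produces the quantum grading. In this paper we use the other changes of the coordinate $z$.

We first consider the translation $z\mapsto z+c$. In characteristic $p$ it has order $p$, yet it degenerates to the identity. By a \textbf{lift} of $K$ to a cover we mean a link which the covering map takes homeomorphically onto $K$.

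\begin{Specialthm}[Theorem \ref{th:lift}]
Let $K'$ be a lift of an annular link $K$ to a cyclic cover whose degree is a power of $p$. Then
$$\dim \AKh(K';\Fp)\le \dim \AKh(K;\Fp).$$
\end{Specialthm}

The full preimage $\widetilde K_m$ is a lift of an explicit $m$-strand cable $K_m$ of $K$ (see section \ref{se:cables}). This gives a counterpart to (\ref{eq:smith}).

\begin{Specialthm}[Corollaries \ref{cor:cable} and \ref{cor:entropy}]
If $m$ is a power of $p$, then
$$\dim \AKh(\widetilde K_m;\Fp)\le \dim \AKh(K_m;\Fp).$$
If $K$ is the closure of a pseudo-Anosov braid with dilatation $\lambda$, then, as $m$ runs over the powers of $2$,
$$\liminf \tfrac1m\log \dim \AKh(K_m;\mathbb F_2)\ge \log\lambda.$$
\end{Specialthm}

The main step, carried out in section \ref{se:trace}, is to show that over any field $\AKh$ is the Hochschild homology of the Cautis--Kamnitzer kernel of a tangle (Theorem \ref{th:annular}).

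In section \ref{se:action} we consider the group $U$ of formal substitutions $z\mapsto z+a_1z^2+a_2z^3+\cdots$. Its Lie algebra is the positive Witt algebra, spanned by the vector fields $D_r=z^{r+1}\partial_z$ for $r\ge1$. Let $\m=z\C[[z]]$, and let $(h,q)$ denote the homological and quantum degrees.

\begin{Specialthm}[Theorems \ref{th:action} and \ref{th:faithful}]
The group $U$ acts on the Khovanov homology of every link, over every field, and commutes with the maps induced by link cobordisms. The operator $D_r$ has bidegree $(2r,2r)$.

Over $\C$, the dual of $\m/\m^{n+1}$ is a direct summand of the homology of one of the torus links $T(n,\pm n)$. In particular every $D_r$ is non-zero, and $U$ acts faithfully on the sum of the homologies of all links.
\end{Specialthm}

Here cobordism maps are those of \cite{CK1}. One consequence is that the class of a surface in the four-ball is killed by all the $D_r$.

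\subsection{Earlier work and open questions}
We rely on the deformation of $Y_n$ over the Beilinson--Drinfeld base. It was used in \cite{CK4} to give a geometric form of the link splitting spectral sequence of Batson--Seed \cite{BS}; an annular version of the latter is due to Martin \cite{Ma}. In those works each component has a single colour. The new point in Theorem 1 is that the colour changes as the component goes around the solid torus.

The description of $\AKh$ as the Hochschild homology of an algebraic bimodule is due to Auroux--Grigsby--Wehrli \cite{AGW} and Beliakova--Putyra--Wehrli \cite{BPW}. The latter also introduced the idea of twisting the trace, which they did using the grading. That coherent sheaves should yield $\AKh$ was suggested in \cite{CKq}. We take the construction of dots from deformations from Cautis--Kamnitzer--Licata \cite{CKL}.

A different Witt action on link homology was found by Khovanov--Rozansky \cite{KR}; see \cite{GR} for recent developments. It reparametrizes the dot variable and preserves the homological degree, whereas ours reparametrizes the colour and changes the homological degree. Operators involving the colour variables appear in work of Gorsky--Hogancamp--Mellit \cite{GHM} and Sano \cite{Sa}. We expect the $D_r$ to be related to the Hamiltonian vector fields which Gorsky--Mellit \cite{GM} consider in triply graded homology.

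Our results fall short of the problem which motivated them, namely to bound the volume of an arbitrary knot in $S^3$ by the Khovanov homology of its cables. The argument needs a class in the first cohomology of the ambient manifold, so it reaches the covers of the solid torus but not those of a knot complement. We also do not prove the categorified wrapping number conjecture discussed in \cite{Ma}.

\section{Geometric background}

\subsection{The varieties}
Fix a field $\kk$. Let $R$ be a commutative noetherian $\kk$-algebra and let $w=(w_1,\dots,w_n)\in R^n$. We call the $w_i$ \textbf{colours}. Following \cite{CK4}, let $Y(w)$ be the $R$-scheme of chains of $R[z]$-modules
$$R[z]^2=L_0\subset L_1\subset\dots\subset L_n$$
in which $\E_i:=L_i/L_{i-1}$ is a line subbundle of the rank two bundle $(z-w_i)^{-1}L_{i-1}/L_{i-1}$. It is a tower of $n$ $\p$-bundles over $R$. For $R=\kk$ and $w=0$ we get the variety $Y_n$ of \cite{CK1}.

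If $w_i=w_{i+1}$, let $X^i\subset Y(w)$ be the locus where $L_{i+1}=(z-w_i)^{-1}L_{i-1}$. Deleting $L_i,L_{i+1}$ and multiplying the later terms by $z-w_i$ defines a $\p$-bundle
$$\pi:X^i\to Y(w_1,\dots,w_{i-1},w_{i+2},\dots,w_n)$$
with relative canonical bundle $\omega_\pi=\E_i\otimes\E_{i+1}^\vee$. For arbitrary $w$, let $w'$ be obtained by exchanging $w_i$ and $w_{i+1}$, and let $Z^i\subset Y(w)\times_RY(w')$ be the locus where $L_j=L_j'$ for all $j\ne i$.

\begin{Lemma}\label{lem:geom}
\begin{enumerate}
\item The $X^i$ are smooth divisors over $R$, and any set of them meets transversely. If $I=(z-w_i)$, the normal bundle of $X^i$ is canonically $\omega_\pi\otimes(I/I^2)^\vee$.
\item $Z^i$ is flat over $R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The equation of $X^i$ determines $L_{i+1}$ in terms of $L_{i-1}$, and so removes one step from the tower. This proves smoothness and transversality. Moreover $X^i$ is the zero scheme of the multiplication map $\E_{i+1}\otimes I/I^2\to\E_i$, which gives the normal bundle.

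The scheme $Z^i$ lies in the $\p$-bundle of lines $L_i'/L_{i-1}\subset L_{i+1}/L_{i-1}$ over $Y(w)$. It is the zero scheme of $z-w_{i+1}:L_i'/L_{i-1}\to\E_i$. The fibres of this bundle over $R$ are smooth and connected, and the equation does not vanish identically on any of them. Hence $Z^i$ is a relative Cartier divisor.
\end{proof}

\subsection{Kernels from tangles}\label{se:kernels}
All functors are derived, and $*$ denotes convolution of kernels relative to $R$. We allow morphisms of every cohomological degree and use the Koszul sign rule. To a cap (which creates two strands), a cup, and the two crossings we assign the kernels
$$\sG=\cO_{X^i}\otimes\E_i',\qquad \sF=\cO_{X^i}\otimes\E_{i+1}^\vee,\qquad \sT=\cO_{Z^i},\qquad \sT'=\cO_{Z^i}\otimes\E_{i+1}^\vee\otimes\E_i'.$$
A prime on a line bundle refers to the second factor. If $T$ is a tangle diagram whose components are coloured by elements of $R$, we write $\Psi(T)$ for the convolution of these kernels. By Lemma \ref{lem:geom}, $\Psi(T)$ commutes with base change.

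For $R=\kk$ and all colours zero, we use the following results of \cite{CK1}.

\begin{enumerate}
\item[(F1)] The right and left adjoints of $\sG$ are $\sF[-1]$ and $\sF[1]$. The adjunctions give a birth $b:\cO_\Delta\to\sF*\sG$ and a death $d:\sF*\sG\to\cO_\Delta$ of degree $-1$. They also give saddles $s:\sG*\sF\to\cO_\Delta$ and $\bar s:\cO_\Delta\to\sG*\sF$ of degree $1$. Each of these four maps spans the space of morphisms of its degree, and there are no morphisms of lower degree. (Lemmas 4.4 and 7.3.)
\item[(F2)] There are distinguished triangles
\begin{gather*}
\cO_\Delta[1]\xrightarrow{b}\sF*\sG\xrightarrow{d}\cO_\Delta[-1],\\
\sG*\sF\to\sT\to\cO_\Delta\xrightarrow{\bar s}\sG*\sF[1],\qquad
\cO_\Delta\to\sT'\to\sG*\sF\xrightarrow{s}\cO_\Delta[1].
\end{gather*}
(Proposition 5.8 and Theorem 4.6.)
\item[(F3)] The two sides of an elementary isotopy have isomorphic kernels, up to shift. Such a kernel $\sP$ has $\Hom(\sP,\sP)=\kk$ and $\Ext^{<0}(\sP,\sP)=0$. Together with the maps in (F1), these isomorphisms attach to each tangle cobordism a morphism which is well defined up to a non-zero scalar. (Theorems 4.2 and 7.2, and the proof of Lemma 7.3.)
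\item[(F4)] Let $V$ have basis $v_0,v_1$. There are isomorphisms $K_0(Y_n)\otimes\kk\cong V^{\otimes n}$ under which $\sG$ inserts $v_1\otimes v_0-v_0\otimes v_1$ and $\sF$ is the corresponding alternating pairing. (Theorem 6.5 at $q=1$.)
\end{enumerate}

In \cite{CK1} the ground field is $\C$. The proofs of (F1)--(F4) use the complex topology only for the transversality of the $X^i$, which we have checked in Lemma \ref{lem:geom}, and the basis $\bigotimes_j\E_j^{\delta_j}$ of $K_0(Y_n)$ is given by the projective bundle theorem. So these statements hold over any field. We will not use the comparison with Khovanov homology from \cite{CK1}, which is a special case of Theorem \ref{th:annular}.

Finally, $\Gm$ acts on $Y_n$ by rescaling $z$, which has weight $2$. We give the kernels the equivariant structures of \cite{CK1}. Then isotopies have weight $0$, and the weight of each of $b,d,s,\bar s$ is minus its degree.

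\subsection{Distinct colours}
Suppose that $R$ is a field, and that the colour $a$ occurs $n_a$ times in $w$. Decomposing each $L_i/L_0$ into generalized eigenspaces of $z$, and using the coordinate $z-a$ on the $a$-eigenspace, we obtain
\begin{equation}\label{eq:product}
Y(w)\cong\prod_a (Y_{n_a})_R.
\end{equation}
The following is essentially contained in \cite{CK4}.

\begin{Lemma}\label{lem:factor}
Let $T_a$ be the diagram formed by the strands of $T$ which have colour $a$. Under (\ref{eq:product}) we have $\Psi(T)\cong\boxtimes_a\Psi(T_a)$.
\end{Lemma}

\begin{proof}
It suffices to treat a single cap, cup or crossing. The line bundle $\E_i$ is pulled back from the factor indexed by $w_i$. On the other factors $z-w_i$ is a unit, so multiplication by it preserves every lattice. Hence the kernel of a cap, a cup, or a crossing of equal colours is the same kernel on one factor times the diagonal on the others.

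If $w_i\ne w_{i+1}$, then $L_i'/L_{i-1}$ is forced to be the $w_{i+1}$-eigenline of $L_{i+1}/L_{i-1}$. So (\ref{eq:product}) identifies $Z^i$ with the diagonal, and $\E_i'\cong\E_{i+1}$ on it. Thus $\sT$ and $\sT'$ both become $\cO_\Delta$.
\end{proof}

\subsection{Dots}
We return to $R=\kk$ and $w=0$. Let $\kappa_i\in H^1(Y_n,T_{Y_n})$ be the Kodaira--Spencer class of the family $Y(w)$ in the direction $\partial/\partial w_i$. Composition with the Atiyah class of the diagonal turns it into an element of $\Ext^2(\cO_\Delta,\cO_\Delta)$, denoted by the same letter. Put
$$x_i:=(-1)^i\kappa_i.$$
This has degree $2$ and weight $-2$. We picture it as a \textbf{dot} on the $i$th strand. A dot at any height of a diagram $T$ gives an endomorphism of $\Psi(T)$. Dots commute with each other, and with morphisms applied at other heights.

We use the following fact \cite{HT,To}. The obstruction to extending a perfect complex over a first order deformation is the action of the Kodaira--Spencer class on it. In particular, a kernel which extends over deformations $\kappa$ and $\kappa'$ of its source and target intertwines $\kappa$ with $\kappa'$.

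\begin{Lemma}\label{lem:dots}
\begin{enumerate}
\item A dot can be moved along a strand past caps and cups. It can be moved through crossings at the cost of a sign.
\item Let $C$ be a fibre of $\pi$ and let $N$ be the normal bundle of $X^i$. The image of $\kappa_i$ in $H^1(C,N)$ is non-zero. If $x$ is a dot on the circle $\sF*\sG$, then $d\,x\,b$ is a non-zero scalar.
\item After rescaling $\bar s$, we have $\bar s\,s=x_i^{\mathrm{in}}+x_i^{\mathrm{out}}$ on $\sG*\sF$. If $2\ne0$ in $\kk$, we also have $s\,\bar s=x_i+x_{i+1}$ on $\cO_\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The kernels $\sG$ and $\sF$ extend in the directions $\partial/\partial w_j$, for $j\neq i,i+1$, and $\partial/\partial w_i+\partial/\partial w_{i+1}$. The crossing kernels extend in all directions, with $w_i$ and $w_{i+1}$ exchanged on the target. This proves (i).

For (ii), consider the family in which $w_i$ varies and the other colours are zero. In its total space, $X^i$ is the zero scheme of $z:L_{i+1}/L_{i-1}\to\E_i$. So on $C$ the sequence of normal bundles is
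$$0\to\cO(-2)\to\cO(-1)^{\oplus2}\to\cO\to0.$$
It does not split, and its class is the image of $\kappa_i$. Hence the divisor $X^i$ does not extend to first order, and neither does the sheaf $\cO_{X^i}\otimes\E_i$. This sheaf is the image of $\cO_{Y_{n-2}}$ under $\sG$, and we have shown that $x_i$ acts non-trivially on it.

If $dxb=0$, then the first triangle in (F2) gives $xb=b\xi$ for some $\xi\in\Ext^2(\cO_\Delta,\cO_\Delta)$ on $Y_{n-2}$. By adjunction the dot on $\sG$ equals $\sG*\xi$. But $\xi$ acts by zero on $\cO_{Y_{n-2}}$ because $H^2(Y_{n-2},\cO)=0$. This is a contradiction.

For (iii), let $u=x_i^{\mathrm{in}}+x_{i+1}^{\mathrm{out}}$. It acts on all terms of the second triangle in (F2), and by (i) it acts by zero on $\sT$. So on the other two terms it factors through $\bar s$. By (F1) there are scalars $\epsilon,\epsilon'$ with
$$u=\epsilon\,\bar s s\ \text{ on }\sG*\sF,\qquad u=\epsilon' s\bar s\ \text{ on }\cO_\Delta.$$
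Let $u$ act on $\sG*\sF*\sG$, and compose it with the birth and death of the circle. Since $db=0$ for degree reasons, the result is $dxb\neq0$. So $\epsilon\ne0$, and we may assume $\epsilon=1$. Now
$$\epsilon' s\bar ss=us=su=s\bar ss.$$
The map $su=2x_is$ corresponds under adjunction to twice the dot on $\sG$. So if $2\ne0$ then $\epsilon'=1$.
\end{proof}

\section{Traces and annular Khovanov homology}\label{se:trace}

\subsection{Definition of annular Khovanov homology}
Let $K$ be a crossingless diagram in the annulus, with $e$ essential circles. Put
$$\sM(K):=V^{\otimes e}\otimes\bigotimes_{c\text{ trivial}}\kk[x_c]/(x_c^2),$$
and let $x_c$ act by zero when $c$ is essential. A saddle from $K$ to $K'$ induces a map $\sM(K)\to\sM(K')$ which intertwines the $x_c$. It is determined by its effect on $V^{\otimes e}$, which is as follows.
\begin{enumerate}
\item[(M1)] A merge involving a trivial circle gives the identity.
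\item[(M2)] A split into circles $c,c'$, not both essential, gives multiplication by $x_c+x_{c'}$.
\item[(M3)] A split into two essential circles inserts $v_0\otimes v_1+v_1\otimes v_0$.
\item[(M4)] A merge of two essential circles into $c$ gives $x_c$ times the pairing in which $v_0\otimes v_1$ and $v_1\otimes v_0$ go to $1$, while $v_0\otimes v_0$ and $v_1\otimes v_1$ go to $0$.
\end{enumerate}
Apply $\sM$ to the cube of resolutions of an annular link diagram, and insert signs so that the faces anticommute. The homology of the resulting complex is $\AKh$ \cite{APS,Ro}.

\subsection{Traces of kernels}
For a kernel $\sP$ on $Y\times Y$, let $\Tr(\sP)=R\Gamma(Y,\Delta^*\sP)$. If $K$ is the annular closure of an $(n,n)$ tangle diagram $T$, put
$$\sA(K):=H^*(\Tr\Psi(T)).$$

\begin{Theorem}\label{th:annular}
Over any field, $\sA(K)\cong\AKh(K;\kk)$. When $n=0$, up to overall shifts, the part of degree $i$ and weight $j$ corresponds to $\Kh^{i+j,j}(K;\kk)$.
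\end{Theorem}

The proof occupies the rest of this section. The projection formula gives natural cyclicity isomorphisms $\Tr(\sP*\sQ)\cong\Tr(\sQ*\sP)$, which make $\Tr$ a shadow on the bicategory of kernels. We use two results from \cite{BPW}. A shadow on a bicategory with duals induces a functor on its horizontal trace, and the horizontal trace of the bicategory of tangles is the category of annular links and cobordisms.

Hence, by (F3), an annular cobordism from $K$ to $K'$ induces a map $\sA(K)\to\sA(K')$ which depends, up to a non-zero scalar, only on its isotopy class. This map is a composite of cyclicity isomorphisms and traces of elementary morphisms. If $S$ is a crossingless tangle, the cobordism $S^1\times S$ induces the usual map on Hochschild homology defined by $\Psi(S)$.

The variety $Y_e$ has a full exceptional collection of equivariant line bundles. So its Hochschild homology is $K_0(Y_e)\otimes\kk$, in degree and weight zero, compatibly with the action of kernels (see \cite{Po}). Thus $\sA$ takes the value $V^{\otimes e}$ on $e$ parallel essential circles. Let us change the sign of $v_1$ in the odd tensor factors. Then by (F4), the products of $S^1$ with a cap and a cup give, up to scalar, the insertion in (M3) and the pairing in (M4).

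\subsection{Crossingless diagrams}
Let $K$ be crossingless, with $e$ essential circles. By Lemma \ref{lem:dots}(i), each circle $c$ defines an operator $x_c$ on $\sA(K)$. These operators are intertwined by isotopies, births and saddles, since a dot can be moved away from the height at which an elementary move takes place.

Let $\sigma_K:V^{\otimes e}\to\sA(K)$ be induced by an isotopy of the essential circles followed by the births of the trivial circles, outer ones first. A system of disjoint discs and essential annuli in a solid torus, with longitudinal annuli, is determined up to isotopy by the boundaries of its components. So $\sigma_K$ is well defined up to scalar.

\begin{Lemma}\label{lem:vertices}
The map $\sigma_K$ extends uniquely to an isomorphism $\sM(K)\to\sA(K)$ which intertwines the $x_c$. In particular, degree plus weight is zero on $\sA(K)$.
\end{Lemma}

\begin{proof}
Let $c$ be an innermost trivial circle. After an isotopy, it consists of one cap followed by one cup. By (F2) and Lemma \ref{lem:dots}(ii), the maps $b$ and $x_cb$ identify $\sA(K)$ with two copies of $\sA(K\smallsetminus c)$. By induction, the maps $(\prod_{c\in J}x_c)\sigma_K$, where $J$ runs over the sets of trivial circles, identify $\sA(K)$ with a direct sum of copies of $V^{\otimes e}$.

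It remains to check the relations among the $x_c$. If $c$ is essential, then $x_c$ commutes with all the maps above and vanishes on $V^{\otimes e}$ for degree reasons. So $x_c=0$.

On $\sG*\sF$ we have $s(x_i^{\mathrm{in}}-x_i^{\mathrm{out}})=0$. So Lemma \ref{lem:dots}(iii) gives $(x_i^{\mathrm{in}})^2=(x_i^{\mathrm{out}})^2$. Any two adjacent circles can be isotoped into this position, and therefore $x_c^2$ does not depend on $c$. If $e>0$, it follows that $x_c^2=0$. If $e=0$, take $c$ to be the circle born first. Then $x_c^2=0$ because the value of $\sA$ on a single trivial circle lies in degrees $\pm1$.
\end{proof}

\begin{Lemma}\label{lem:edges}
Under these isomorphisms, the map $f:\sA(K)\to\sA(K')$ induced by a saddle is a non-zero multiple of the map given by (M1)--(M4).
\end{Lemma}

\begin{proof}
Since $f$ intertwines dots, we need only compute $f\sigma_K$. All equalities below hold up to non-zero scalars.

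In case (M1) the composite surface consists of annuli and discs, so $f\sigma_K=\sigma_{K'}$. In case (M3), for the same reason, $f\sigma_K$ is the insertion followed by $\sigma_{K'}$.

In case (M2), let $g$ be the reverse saddle, which is of type (M1). By Lemma \ref{lem:dots}(iii),
$$f\sigma_K=fg\,\sigma_{K'}=(x_c+x_{c'})\sigma_{K'}.$$

In case (M4), the births of the other trivial circles can be postponed until after the saddle. So we may assume that $c$ is the only trivial circle. Then $f\sigma_K$ has degree $1$, so it equals $x_c\sigma_{K'}\phi$ for some $\phi:V^{\otimes e}\to V^{\otimes e-2}$. Composing with the death of $c$ shows that $\phi$ is induced by the product of $S^1$ with a cup.
\end{proof}

\subsection{Proof of Theorem \ref{th:annular}}
Let $K_\delta$ denote the resolutions of $K$, and let $|\delta|$ be the number of $1$-smoothings. Applying (F2) at every crossing gives a finite filtration of $\Psi(T)$, as in \cite[Proposition 8.6]{CK1}. We obtain a spectral sequence converging to $\sA(K)$, whose first page is $\bigoplus_\delta\sA(K_\delta)$ and whose first differential is the sum of the saddle maps. The weights of $\sA(K_\delta)$ are shifted by $|\delta|$, so by Lemma \ref{lem:vertices} degree plus weight equals $|\delta|$ on this summand. Every differential raises degree by one and preserves weight. Hence the higher differentials vanish. This also accounts for the statement about gradings.

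By Lemma \ref{lem:edges}, the first page is the cube defining $\AKh$, except that each edge is multiplied by a non-zero scalar. We must show that these scalars can be turned into a sign assignment by rescaling the vertices. In characteristic $2$ we may assume $\kk=\mathbb F_2$, and there is nothing to prove. So assume $2\ne0$.

Consider a face, given by two crossings. Let $\alpha_0,\alpha_1$ be the scalars on the two edges belonging to the first crossing, indexed by the smoothing of the second. Define $\beta_0,\beta_1$ with the roles reversed. Since the cube is contractible, it is enough to prove
\begin{equation}\label{eq:face}
\alpha_0\beta_1=-\beta_0\alpha_1.
\end{equation}
Saddles at different heights anticommute, as they have degree $1$. So (\ref{eq:face}) holds whenever the composite around the face is non-zero for $\sM$.

In general, we reverse the direction of one or both saddles. Let $\bar\alpha_0,\bar\alpha_1$ be the scalars for the reverse of the first saddle. The two relations of Lemma \ref{lem:dots}(iii) also hold for $\sM$. At least one of the three circles involved in a saddle is trivial, and at the corresponding end of the edge the sum of the two dots is non-zero. Hence $\alpha_0\bar\alpha_0=\alpha_1\bar\alpha_1$. It follows that (\ref{eq:face}) is equivalent to the analogous equation for the face with the first saddle reversed, and likewise for the second saddle. Thus we may start from any of the four vertices.

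If the two saddles involve disjoint sets of circles, the composite is non-zero. Otherwise we start from a vertex at which one of the circles involved is trivial. If only one circle is involved there, then (M1)--(M4) show that the composite is either $1\mapsto 2x_c$ or a non-zero double split. If two are involved, one route begins with a merge of type (M1), and the composite is non-zero. The same is true if three are involved. This proves (\ref{eq:face}). \qed

\section{Lifting links to covers}

\subsection{The lifting inequality}

\begin{Theorem}\label{th:lift}
Let $K'$ be a lift of an annular link $K$ to the $m$-fold cyclic cover, where $m$ is a power of $p$. Then $\dim\AKh(K';\Fp)\le\dim\AKh(K;\Fp)$.
\end{Theorem}

\begin{proof}
The image of $K'$ in each intermediate cover is a lift of $K$. So by induction we may assume $m=p$. Let $\kk=\Fp$.

Write $K$ as the closure of an $(n,n)$ tangle diagram $T$. The cover is a cycle of copies of $D^2\times[0,1]$ indexed by $a\in\Fp$, in which the output of copy $a-1$ is glued to the input of copy $a$. Label each component of $T$ by the copy which contains its lift, and let $T_a$ consist of the components labelled $a$. Then $K'$ is the closure of $T_{p-1}\circ\dots\circ T_0$. If the $i$th input of $T$ has label $a_i$, then its $i$th output has label $a_i-1$.

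Let $R=\kk[c]$, and colour $T_a$ by $ac$. Then $\Psi(T)$ is a kernel from $Y(w)$ to $Y(w^-)$, where $w_i=a_ic$ and $w_i^-=w_i-c$. The substitution $z\mapsto z-c$ preserves $L_0$ and takes $z-w_i^-$ to $z-w_i$. So it defines an isomorphism of $R$-schemes
$$\tau:Y(w^-)\to Y(w).$$
Consider the trace relative to $R$,
$$\mathcal C:=\Tr\big((\mathrm{id}\times\tau)_*\Psi(T)\big).$$
Since $Y(w)$ is smooth and projective over $R$, this is a perfect complex of $R$-modules, and its formation commutes with base change.

At $c=0$ all colours vanish and $\tau$ is the identity. So the cohomology of this fibre of $\mathcal C$ is $\sA(K)$.

Over $\kk(c)$ the $p$ colours are distinct. Let $n_a$ be the number of inputs of $T_a$, which is also the number of outputs of $T_{a-1}$. By Lemma \ref{lem:factor}, $\Psi(T)\cong\boxtimes_a\Psi(T_a)$. The map $\tau$ takes the coordinate $z-(a-1)c$ to $z-ac$. So it carries the factor of $Y(w^-)$ with colour $(a-1)c$ identically onto the factor of $Y(w)$ with colour $ac$. Hence the generic fibre of $\mathcal C$ is
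$$R\Gamma\Big(\prod_{a\in\Fp}Y_{n_a},\ \bigotimes_{a}\mathrm{pr}_{a,a+1}^*\Psi(T_a)\Big)\otimes\kk(c).$$
By the projection formula this equals $\Tr\big(\Psi(T_{p-1})*\dots*\Psi(T_0)\big)\otimes\kk(c)$, whose cohomology is $\sA(K')\otimes\kk(c)$.

Semicontinuity now gives $\dim\sA(K')\le\dim\sA(K)$, and we conclude by Theorem \ref{th:annular}.
\end{proof}

For example, the closure of the $2$-braid $\sigma_1$ has homology of dimension $4$. It lifts to the core of the double cover, whose homology has dimension $2$.

\begin{Corollary}
If $K'$ is a lift of $K$ to the universal cover $D^2\times\mathbb R$, then $\dim\Kh(K';\kk)\le\dim\AKh(K;\kk)$ for every field $\kk$.
\end{Corollary}

\begin{proof}
For a large power $m$ of $p$, a ball containing $K'$ embeds in the $m$-fold cover. This gives the result in characteristic $p$. Taking $p$ large gives it in characteristic zero.
\end{proof}

\subsection{Cables}\label{se:cables}
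Let $K$ be the closure of an oriented diagram $T$. Replace each strand of $T$ by $m$ parallel copies, numbered by $\mathbb Z/m$ from left to right with respect to the orientation. To each bundle of outputs append the braid $(\sigma_1\cdots\sigma_{m-1})^{\pm1}$, with the sign chosen so that in the closure the output numbered $a-1$ is joined to the input numbered $a$. The closure $K_m$ is an $m$-strand cable of $K$.

\begin{Corollary}\label{cor:cable}
If $m$ is a power of $p$, then $\dim\AKh(\widetilde K_m;\Fp)\le\dim\AKh(K_m;\Fp)$.
\end{Corollary}

\begin{proof}
Place the strands numbered $a$ in the $a$th sheet of the cover. This defines a lift of $K_m$ which meets each sheet in a copy of $T$. So it is isotopic to $\widetilde K_m$, and Theorem \ref{th:lift} applies.
\end{proof}

\begin{Corollary}\label{cor:entropy}
Let $K$ be the closure of a pseudo-Anosov $n$-braid $\beta$ with dilatation $\lambda$. Let $v$ be the hyperbolic volume of its complement in the solid torus. As $m$ runs over the powers of $2$,
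$$\liminf\tfrac1m\log\dim\AKh(K_m;\mathbb F_2)\ \ge\ \log\lambda\ \ge\ \frac{v}{3\pi(n-1)}.$$
\end{Corollary}

\begin{proof}
The second inequality is the theorem of Kojima--McShane \cite{KM}. For the first, by Corollary \ref{cor:cable} we may replace $K_m$ by $\widetilde K_m$, which is the closure of $\beta^m$. Adding a disjoint strand doubles the dimension, so we may assume that the number of strands is odd.

The axis then lifts to a fibred knot in the double branched cover of $\widetilde K_m$. Its monodromy is $\phi^m$, where $\phi$ is the lift of $\beta$. The spectral sequence of Roberts \cite{Ro} bounds the dimension of its knot Floer homology by $\dim\AKh(\widetilde K_m;\mathbb F_2)$. By Ni \cite{Ni} and Ghiggini--Spano \cite{GS}, the dimension of this knot Floer homology is at least the minimal number of fixed points in the isotopy class of $\phi^m$. Since $\phi$ has a pseudo-Anosov piece with dilatation $\lambda$, this number grows with exponential rate $\log\lambda$ by Nielsen--Thurston theory.
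\end{proof}

\section{The action of formal changes of coordinate}\label{se:action}

\subsection{Equivariant kernels}
Let $\bG=U\rtimes\Gm$. This group acts on $\kk[[z]]$ and preserves the ideal $(z)$. We may regard the points of $Y_n$ as chains of lattices in $\kk((z))^2$. So $\bG$ acts on $Y_n$, extending the action of $\Gm$. The subvarieties $X^i$ and $Z^i$, the map $\pi$, and the line bundles $\E_i$ are defined in terms of the ideal $(z)$ alone. Hence the kernels of section \ref{se:kernels} are $\bG$-equivariant. For any finite set of diagrams the action factors through a quotient of finite type, and we work in the equivariant derived category of such a quotient.

For a link diagram $K$ in the plane, let $H^{i,j}(K)$ be the part of the cohomology of $\Psi(K)$ in degree $i$ and weight $j$, normalized as in \cite{CK1}. By Theorem \ref{th:annular}, this is $\Kh^{i+j,j}(K;\kk)$. We have just made each $H^i(K)=\bigoplus_jH^{i,j}(K)$ into a representation of $\bG$.

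\begin{Lemma}\label{lem:rigid}
Let $\sP,\sQ$ be $\bG$-equivariant kernels. Suppose that, non-equivariantly, $\Ext^{<0}(\sP,\sQ)=0$ and $\dim\Hom(\sP,\sQ)=1$. Then every $\Gm$-equivariant morphism $\sP\to\sQ$ lifts to a $\bG$-equivariant one.
\end{Lemma}

\begin{proof}
The equivariant $\RHom$ is obtained from the ordinary one by taking derived invariants. Since there are no negative $\Ext$ groups, $\Hom_\bG(\sP,\sQ)=\Hom(\sP,\sQ)^\bG$. The unipotent group $U$ acts trivially on any line.
\end{proof}

\begin{Theorem}\label{th:action}
The maps on $H(K)$ induced by isotopies and by link cobordisms commute with $U$. In particular, the representation $H(K)$ is a link invariant. The operator $D_r$ maps $\Kh^{h,q}$ to $\Kh^{h+2r,q+2r}$.
\end{Theorem}

\begin{proof}
By (F1) and (F3), Lemma \ref{lem:rigid} applies to each elementary isotopy, birth, death and saddle, after a shift in degree and weight. Convolving an equivariant morphism with equivariant kernels gives an equivariant morphism. This proves the first statement. The operator $D_r$ preserves $i$ and has weight $2r$, which gives the last.
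\end{proof}

\subsection{Torus links}
Now let $\kk=\C$. To show that the action is non-trivial, we need the dimensions of three diagonals in the homology of a torus link.

\begin{Lemma}\label{lem:torus}
Let $n\ge2$. For $K$ one of the links $T(n,\pm n)$, there are integers $i_0,j_0$ with the following properties.
\begin{enumerate}
\item $H^i(K)=0$ unless $i_0\le i\le i_0+2n$, and $H^{i_0+1}(K)=0$.
\item $H^{i_0}(K)$ is a line of weight $j_0$.
\item $H^{i_0+2}(K)$ is a subquotient of a sum of $n$ lines, of weights $j_0-2,j_0-4,\dots,j_0-2n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal J\subset\C[x_1,\dots,x_n,y_1,\dots,y_n]\otimes\Lambda[\theta_1,\dots,\theta_n]$ be the ideal generated by the antisymmetric elements. Gorsky--Hogancamp \cite{GH} show that the triply graded homology of $T(n,n)$ is $\mathcal J/(y)\mathcal J$. Rasmussen's spectral sequence \cite{Ra,We} starts from this space and converges to the Khovanov homology of $K$; conventions affect only which mirror image occurs. In it, $x,y,\theta$ have bidegrees $(h,q)=(0,-2),(2,2),(-1,-4)$, and the differentials have bidegree $(1,0)$. So $x,y,\theta$ have degrees $2,0,3$ for the grading $i=h-q$.

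In degree $0$, $\mathcal J$ is generated over $\C[y]$ by the Vandermonde determinant $\delta(y)$, and in degree $1$ it vanishes. Thus the class of $\delta(y)$ survives. In degree $2$, $\mathcal J$ is generated by
$$\delta(y)\sum_{l=1}^n\frac{y_l^{\,r}x_l}{\prod_{j\ne l}(y_l-y_j)},\qquad 0\le r\le n-1.$$
Indeed, these span the antisymmetric elements linear in $x$ over the symmetric polynomials in $y$, and each $x_l\delta(y)$ is a $\C[y]$-combination of them by Lagrange interpolation. Their weights, relative to $\delta(y)$, are $-2n,\dots,-2$.

It remains to prove the upper bound on $i$. Ng \cite{Ng} shows that wherever the Khovanov homology of a link is non-zero, $q-h$ is at least the Thurston--Bennequin number of any Legendrian representative. The links $T(n,n)$ and $T(n,-n)$ have representatives with Thurston--Bennequin numbers $n^2-2n$ and $-n^2$, and their homologies are dual. So $i$ ranges over an interval of length at most $2n$.
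\end{proof}

\begin{Theorem}\label{th:faithful}
For $K$ as in Lemma \ref{lem:torus}, $H^{i_0+2}(K)$ is isomorphic, as a representation of $U$, to the dual of $\m/\m^{n+1}$.
\end{Theorem}

\begin{proof}
Choose a plat diagram of $K$ in which each component has one cap, one cup and no self-crossings. Let $R=\C[w_1,\dots,w_n]$, and give the colour $w_j$ to the component through the $j$th cup. On $Y(w_1,w_1,\dots,w_n,w_n)$ we have two objects. The first, $A$, is given by $n$ adjacent caps. The second, $B$, is given by the diagram of $K$ with its cups removed. Put
$$\mathcal C:=\RHom(A,B).$$
This is a graded perfect complex over $R$. By (F1) and Lemma \ref{lem:rigid}, its fibre at $w=0$ computes the representation $H(K)$, up to a shift and a character. We shift it so that $i_0=0$.

The object $A$ is a line bundle on $P=X^1\cap X^3\cap\dots\cap X^{2n-1}\cong(\p)^n_R$. By Lemma \ref{lem:geom}, the normal bundle of $P$ is $N=\bigoplus_jN_j$, where $N_j$ is the canonical bundle of the $j$th factor tensored with the dual of $(z-w_j)/(z-w_j)^2$. Denote the class of $z-w_j$ by $dw_j$. Since $H^a(P,\wedge^bN)=0$ for $a\ne b$, the algebra $\Ext^*(A,A)$ has rank $\binom nb$ in degree $2b$ and vanishes in odd degrees. Moreover
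\begin{equation}\label{eq:ext2}
\Ext^2(A,A)^\vee=H^1(P,N)^\vee=\bigoplus_jR\,dw_j.
\end{equation}

By Lemma \ref{lem:factor}, $B$ is isomorphic to a shift of $A$ over the fraction field of $R$. So the generic cohomology of $\mathcal C$ is a shift of $\Ext^*(A,A)$. By Lemma \ref{lem:torus}(i) and semicontinuity, this shift is zero. The generic ranks in degrees $0,1,2$ are therefore $1,0,n$, and these equal the bounds of Lemma \ref{lem:torus}. Hence the minimal free model of $\mathcal C$ has no differentials leaving these degrees. So $H^0(\mathcal C)$ and $H^2(\mathcal C)$ are free and commute with base change, and
$$M:=\Hom_R\big(H^2(\mathcal C),H^0(\mathcal C)\big)$$
has one generator in each of the weights $2,4,\dots,2n$. The composition map $\Ext^2(A,A)\otimes H^0(\mathcal C)\to H^2(\mathcal C)$ is generically an isomorphism. Dualizing it and using (\ref{eq:ext2}), we get an injection
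$$\mu:M\to\bigoplus_jR\,dw_j.$$

Let $\eta\in M$ be the generator of weight $2$. Then $\mu(\eta)=\sum_jc_j\,dw_j$ for constants $c_j$, not all zero. We claim that every $c_j$ is non-zero.

At $w=0$, a dot on the $j$th component acts on $A$ by the image of $\kappa_{2j-1}$ in $H^1(P,N)$, up to sign. This lies in $H^1(P,N_j)$, because the other divisors extend in this direction, and it is non-zero by Lemma \ref{lem:dots}(ii). So $c_j\ne0$ exactly when a dot on the $j$th component acts non-trivially on $H^0(K)$. By Lemma \ref{lem:dots}(i), isotopies intertwine dots up to sign. Since $K$ is a union of fibres of a Hopf fibration, its components are permuted transitively by isotopies. The claim follows.

Now let $\bar R=R/(w_1,\dots,w_n)^{n+1}$, and let $\bG$ act on each $w_j$ as it does on $z$. The action on $\bar R[[z]]$ preserves each ideal $(z-w_j)$. So over $\bar R$ all our varieties and kernels are $\bG$-equivariant, and so is $\mu$. A substitution $g$ multiplies the class of $z-w_j$ by $g'(w_j)$, which means that $dw_j$ transforms as a differential. Thus
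$$\mu(D_r\eta)=(r+1)\sum_jc_jw_j^{\,r}\,dw_j,\qquad 1\le r\le n-1.$$
These identities take place in weights at most $2n$, which are unaffected by passing to $\bar R$. So we may regard them as identities over $R$.

By the Vandermonde determinant, $\eta,D_1\eta,\dots,D_{n-1}\eta$ are linearly independent over $R$. They have the same weights as a basis of $M$, so they form a basis. Hence the equivariant map
$$f\mapsto\mu^{-1}\Big(\sum_jc_j\,df(w_j)\Big)$$
induces an isomorphism from $\m/\m^{n+1}$ to the fibre of $M$ at $w=0$. This fibre is the dual of $H^2(K)$, twisted by a character which is trivial on $U$.
\end{proof}

An element of $U$ acts trivially on $\m/\m^{n+1}$ only if it is the identity modulo $z^{n+1}$. This gives the faithfulness asserted in the introduction. For $n=2$, the theorem says that $D_1$ is an isomorphism from $\Kh^{-2,-4}$ to $\Kh^{0,-2}$ for the negative Hopf link.

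\end{document}
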